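\documentclass[12pt]{article}
\usepackage[paperwidth=21cm,paperheight=26cm,textwidth=16cm,textheight=20.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Ppoly}{\ensuremath{{\sf P/poly}}\xspace}
\newcommand{\NP}{\ensuremath{{\sf NP}}\xspace}
\newcommand{\Circuit}{\ensuremath{{\sf Circuit}}\xspace}
\newcommand{\MCSP}{\ensuremath{{\sf MCSP}}\xspace}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\zo}{\{0,1\}}

\begin{document}

\title{Learning without queries from natural proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carmosino, Impagliazzo, Kabanets and Kolokolova (2016) turned natural proofs of circuit lower bounds into algorithms which learn small circuits with membership queries. It has remained open whether random examples suffice. We show that they do, for general Boolean circuits and non-uniform learners. In fact, a natural property lets us learn every distribution generated by a small circuit, in the worst case and from independent samples alone. The converse holds too. Hence natural proofs, learning with membership queries over the uniform distribution, learning from random examples over unknown samplable distributions, and distribution learning are all equivalent, both for polynomial-size and for subexponential-size learners.

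Besides the natural property, the learner needs only a short advice string, which does not depend on the target. We construct an oracle relative to which natural properties exist but neither the advice nor the samplability of the examples can be dropped.
\end{abstract}

\section{Introduction}

Many proofs of circuit lower bounds contain an efficient test which accepts many truth-tables and rejects all easy ones. Razborov and Rudich \cite{RR} called such tests natural properties and showed that they break pseudorandom generators. One would like to know what else they can do. In particular, does a test which recognizes the presence of structure allow us to find the structure in data?
\medskip

Carmosino, Impagliazzo, Kabanets and Kolokolova \cite{CIKK} showed that a natural property yields a learning algorithm over the uniform distribution. Oliveira and Santhanam \cite{OS} developed this into equivalences and a learning speedup, and Pich \cite{P} added a characterisation by interactive witnessing of lower bounds. These characterisations concern learning with {\em membership queries}. The learner feeds the natural property with the output of a Nisan-Wigderson generator based on the target, so it needs the values of the target on highly correlated inputs. The learner in Valiant's basic model \cite{Val} receives only random examples.

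Whether natural properties give learning from random examples has been open since \cite{CIKK}; see \cite{GK,Kar} for statements of the problem and \cite{GNO} for a recent survey of the area. The known worst-case learners from random examples start from assumptions which appear stronger: an algorithm for circuit minimization of partial functions \cite{Vad,ILO,P}, the absence of succinct non-uniform pseudorandom functions \cite[Theorem 5]{P}, average-case easiness of \NP \cite{HN21}, or algorithms for time-bounded Kolmogorov complexity \cite{GK,HN25}.

\subsection{Our contribution}

We solve the problem for general circuits in the non-uniform model, which is the model used in \cite{P}.
\medskip

\noindent {\bf Learning from independent samples.} Suppose $R$ is a natural property of truth-tables of length $N=2^\ell$, useful against circuits of size $poly(s,\ell,1/\epsilon)$. Our main result is an algorithm which runs in time $poly(N)$, with an oracle for $R$ and $poly(s,\ell,1/\epsilon)$ bits of advice, and learns every distribution sampled by a circuit of size $s$ up to Kullback-Leibler divergence $\epsilon$, cf. Theorem \ref{t:main}. It sees only independent samples, and the same advice works for all samplers. When the samples are labelled examples, we get a classifier which is almost as accurate as the best possible one. This covers PAC learning of small circuits over every unknown samplable distribution, also in the presence of any efficiently samplable noise.
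\medskip

\noindent {\bf {\em Relation to earlier learners.}} Binnendyk et al. \cite{BCKRS} extended \cite{CIKK} to distributions with a known sampler, still using queries. Karchmer \cite{Kar} learned from random examples using a special family of natural proofs, on average over the target. Average-case learning also follows from the absence of one-way functions \cite{BFKL,HN23}. Closest to our conclusion are the worst-case agnostic learners of Hirahara and Nanashima \cite{HN21} and Goldberg and Kabanets \cite{GK}, and the worst-case distribution learner of Hirahara and Nanashima \cite{HN25}. Their assumptions imply the existence of natural properties, and no converse is known. Their learners are uniform, and \cite{HN25} handles dependent samples as well. Our learner takes advice, but its assumption is necessary as well as sufficient.
\medskip

\noindent {\bf Breaking unknown generators.} The key step converts $R$ into one test which distinguishes independent outputs of {\em every} small generator from random strings, without access to the generator, cf. Theorem \ref{t:break}. Razborov and Rudich break a given generator by placing it at all levels of the tree of Goldreich, Goldwasser and Micali \cite{GGM}, so their distinguisher has to evaluate it. We instead build the tree from the leaves towards the root, each time inserting any generator which the current test fails to break. The process cannot reach the root, since $R$ would then accept an easy function. When it gets stuck, the current test breaks everything. The inserted generators form the advice.
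\medskip

\noindent {\bf {\em Relation to known techniques.}} Cascades with an independent key at each level are familiar from constructions of pseudorandom functions out of weak ones \cite{NR,MS}. The point here is that the keys can be chosen against $R$, so nobody has to sample them. This is close in spirit to the use of the Min-Max theorem in \cite{OS,P}. To pass from the test to a learner we use the conversion of false entropy to pseudorandomness of H{\aa}stad et al. \cite{HILL}, the link between pseudoentropy and KL divergence of Vadhan and Zheng \cite{VZ}, and boosting with calibration as in \cite{TTV,GHKRW}. We prove the forms of these tools that we need.
\medskip

\noindent {\bf Equivalences and learning speedup.} It follows that, for non-uniform learners of general circuits over the uniform distribution, membership queries do not help, and that supervised learning is as hard as learning all samplable distributions, cf. Theorem \ref{t:equiv}. We also get a speedup which removes queries. If p-size circuits can be learned with queries in size $2^n/n$, then they can be learned from random examples, over all samplable distributions, in size $2^{n^{o(1)}}$, cf. Corollary \ref{c:speed}. The speedups in \cite{OS,P} produce learners which use queries, even when the original learner does not.
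\medskip

\noindent {\bf Limits of relativizing constructions.} Theorem \ref{t:main} needs advice and samplability. Theorem \ref{t:oracle} shows that no relativizing proof can remove either of them. In particular, relative to an oracle, the problem above has a negative answer for uniform learners and a positive answer for non-uniform ones.

\section{Preliminaries}

Logarithms are binary and $[n]=\{1,\dots,n\}$. $\Circuit[s]$ is the class of circuits with at most $s$ gates $\wedge,\vee,\neg$ of fan-in at most two. $U_k$ is uniform on $\zo^k$, and $Y^t$ consists of $t$ independent copies of $Y$. We write $H$ for Shannon entropy and $\KL(P\|Q)=\sum_xP(x)\log(P(x)/Q(x))$. Inside $H$ and $\KL$, a number $p\in[0,1]$ stands for a bit which is 1 with probability $p$. A distribution is {\em $s$-samplable} if it is the output, on a uniformly random input, of a circuit with at most $s$ inputs, $s$ gates and $s$ outputs.

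\begin{definition}[Natural property \cite{RR}]
Let $N=2^\ell$. A function $R:\zo^N\to\zo$ is a property of density $\delta$ useful against $\Circuit[u]$ if $\Pr[R(U_N)=1]\ge\delta$ and $R$ rejects the truth-table of every $\ell$-input function in $\Circuit[u]$. A sequence of such properties, for all large $\ell$, is \Ppoly-natural if they have density $1/N^{O(1)}$ and circuits of size $N^{O(1)}$.
\end{definition}

\begin{definition}[PAC learning]
A randomized learner learns a class of Boolean functions over the uniform distribution up to error $\epsilon$ with confidence $\beta$ if, for every $f$ in the class, with probability at least $\beta$ it outputs a circuit which differs from $f$ on at most an $\epsilon$-fraction of inputs. With membership queries, it has an oracle for $f$. With random examples, it receives pairs $(x,f(x))$ for independent uniform $x$.
\end{definition}

The size of a learning circuit is understood to bound the lengths of its input and output as well.

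\begin{definition}[Distribution learning, cf. \cite{KMRRSS}]
A model on $\zo^n$ is a list of circuits $h_1,\dots,h_n$, where $h_i$ maps $\zo^{i-1}$ to dyadic numbers in $[0,1]$. It defines the distribution $Q$ in which $x_i=1$ with probability $h_i(x_1,\dots,x_{i-1})$, given the preceding bits. A learner learns a class of distributions up to error $\epsilon$ with confidence $\beta$ if, for every $P$ in the class, given independent samples of $P$, with probability at least $\beta$ it outputs a model with $\KL(P\|Q)\le\epsilon$.
\end{definition}

A model allows us both to sample from $Q$ and to compute its probabilities. If $p_i(x_{<i})$ denotes the probability under $P$ that $x_i=1$ given $x_{<i}=x_1,\dots,x_{i-1}$, the chain rule says
\begin{equation}\label{e:chain}
\KL(P\|Q)=\sum_{i=1}^n\E_{x\sim P}\,\KL\big(p_i(x_{<i})\,\|\,h_i(x_{<i})\big).
\end{equation}

We need a standard extraction lemma.

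\begin{lemma}[cf. \cite{HILL}]\label{l:hash}
Let $(V,W)$ be jointly distributed with $V\in\zo^m$, and let $(V^t,W^t)$ be $t$ independent copies of the pair. Let $0<\eta\le1$ and $1\le a\le t(H(V|W)-\eta)$. If $A$ is a uniformly random $a\times tm$ matrix over $\mathbb F_2$, then $(W^t,A,AV^t)$ has statistical distance at most $2e^{-t\eta^4/(200m^2)}$ from $(W^t,A,U_a)$.
\end{lemma}

\proof Let $\iota$ be the value of $-\log\Pr[V=v\mid W=w]$ at $(v,w)=(V,W)$. Then $\E\iota=H(V|W)$ and $\Pr[\iota>x]\le2^{m-x}$. Truncating $\iota$ at $K=5m/\eta$ therefore lowers its expectation by at most $2^{1+m-K}\le\eta/4$. Hoeffding's inequality for the truncated variables shows that, except with probability $e^{-t\eta^2/(8K^2)}=e^{-t\eta^4/(200m^2)}$, the outcome $(v,w)$ of $(V^t,W^t)$ satisfies
$$\Pr[V^t=v\mid W^t=w]\le\rho:=2^{-t(H(V|W)-\eta/2)}.$$
Fix $w$ and let $\mu$ be the conditional distribution of $V^t$ restricted to such $v$, without normalization. Two distinct strings collide under $A$ with probability $2^{-a}$. So the expected squared $\ell_2$-distance between the image of $\mu$ and the uniform measure of the same mass is at most $\sum_v\mu(v)^2\le\rho$. The expected $\ell_1$-distance is then at most $\sqrt{2^a\rho}\le2^{-t\eta/4}\le e^{-t\eta^4/(200m^2)}$. Adding the two errors proves the lemma. \qed

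\section{Breaking unknown generators}

\begin{theorem}[One test for all generators]\label{t:break}
Let $\ell,k,\sigma\ge1$ and $N=2^\ell$. Let $R:\zo^N\to\zo$ be a property of density $\delta>0$ useful against $\Circuit[8\ell k\sigma]$. Then there are a power of two $M\le N$ and a randomized test $T$ such that for every $G:\zo^k\to\zo^{k+1}$ computable with $\sigma$ gates,
$$\Pr[T(U_{k+1}^M)=1]-\Pr[T(G(U_k)^M)=1]\ge\frac{\delta}{\ell k}.$$
The test is computed by a fixed algorithm in time $poly(N,k,\sigma)$, with one call to $R$ and $poly(\ell,k,\sigma)$ bits of advice.
\end{theorem}

\proof Call maps $G$ as in the statement generators, and put $L=\ell k$. For $0\le i<\ell$ and $0\le j<k$, let $V_{ik+j}$ be the set of lists of $2^i$ strings of length $k+j$, indexed by $\zo^i$. Let $V_L$ be the set of lists of $N$ strings of length $k$, indexed by $\zo^\ell$.

For $p=ik+j$, a generator $G$ induces a map $G^{(p)}:V_p\to V_{p+1}$. It replaces each string $xw$ of the list, where $|x|=k$, by $G(x)w$. If $j=k-1$, the new strings have length $2k$, and the map then cuts the string with index $y$ into two halves with indices $y0$ and $y1$.

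We define tests $T_p:V_p\to\zo$ for $p=L,L-1,\dots$ as long as we can. Let $a_p$ be the probability that $T_p$ accepts a uniformly random element of $V_p$. The test $T_L$ applies $R$ to the first bits of the $N$ strings, so $a_L\ge\delta$. Suppose $T_{p+1}$ has been defined. If some generator $G$ satisfies
\begin{equation}\label{e:step}
\Pr_{v\in V_p}[T_{p+1}(G^{(p)}(v))=1]>a_{p+1}-\delta/L,
\end{equation}
choose one, call it $G_p$, and set $T_p=T_{p+1}\circ G_p^{(p)}$. Otherwise, stop at $p$.

\begin{claim} The process stops at some $p\ge0$. \end{claim}

Otherwise $T_0$ is defined and $a_0>a_L-\delta\ge0$, so $T_0$ accepts some $x\in V_0=\zo^k$. Consider the truth-table which $T_0$ passes to $R$ on input $x$. Its entry with index $y\in\zo^\ell$ can be computed by following one branch of the tree. Start with $x$. For $i=0,\dots,\ell-1$, apply $G_{ik},\dots,G_{ik+k-1}$ in turn to the first $k$ bits of the current string, and keep the half of the result selected by $y_{i+1}$. Finally, output the first bit. With $x$ hardwired, this takes at most $L\sigma+\ell(3k+1)+3\le8\ell k\sigma$ gates. So $R$ rejects the table, a contradiction. This proves the claim.
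\medskip

Suppose the process stops at $p=ik+j$, and let $M=2^i$. Given $M$ strings of length $k+1$, the test $T$ appends $j$ fresh random bits to each of them, cuts them into halves if $j=k-1$, and applies $T_{p+1}$. On uniformly random strings it accepts with probability $a_{p+1}$. On independent outputs of $G$ it accepts with the probability on the left of (\ref{e:step}). Since (\ref{e:step}) fails for every generator, $T$ has the required advantage. The advice consists of the parameters, $p$, and the circuits $G_{p+1},\dots,G_{L-1}$. \qed
\bigskip

Theorem \ref{t:break} already removes membership queries from weak learning. For a small circuit $f$, independent outputs of $G(x)=(x,f(x))$ are just random examples, and the hybrid argument of Blum, Furst, Kearns and Lipton \cite{BFKL}, cf. \cite[Lemma 1]{P}, turns $T$ into a weak predictor for $f$. In the next section we obtain small error and arbitrary samplers at the same time.

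\section{Learning from independent samples}

\begin{theorem}[Learning without queries]\label{t:main}
There are a constant $c$ and a randomized oracle algorithm $\mathcal A$ for which the following holds. Let $s,\ell\ge1$, $\epsilon,\delta\in(0,1/2]$ and $N=2^\ell$. Let $R:\zo^N\to\zo$ be a property of density $\delta$ useful against $\Circuit[u]$, where
$$u=\left(\frac{s\log(N/\delta)}{\epsilon}\right)^c.$$
Then there is an advice string of length at most $u$ with which $\mathcal A^R$ learns all $s$-samplable distributions up to error $\epsilon$, with confidence $1-2^{-N}$, in time $(N/\delta)^c$. The circuits of the resulting model use $R$-gates.
\end{theorem}

\proof We first use Theorem \ref{t:break} to detect that a distribution has more entropy than a samplable one. We then learn the bits of the target one at a time, improving a hypothesis until no excess entropy is left.
\medskip

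\noindent {\bf Parameters.} We may assume that $\delta$ is a power of $1/2$. Let $\eta$ be the largest power of $1/2$ with $\eta\le\epsilon/(6s)$, and let $\tau=\eta^2/16$. Let $m$ be the least power of two with $m\ge s+\log(1/\tau)+6$. For a power of two $t$ put
$$k=tm+2(tm)^2,\qquad\Delta=\frac{\delta}{\ell k},\qquad\nu=2e^{-t\eta^4/(200m^2)}.$$
Choose the least such $t$ with $t\eta\ge1$ and $\nu\le\Delta/(4N)$. Then $t$ and $k$ are bounded by a fixed polynomial in $s\log(N/\delta)/\epsilon$. For large $c$ we can therefore apply Theorem \ref{t:break} with $\sigma=5k$. We obtain $M$ and a test $T$ with advantage $\Delta$, whose advice, together with our parameters, fits into $u$ bits. This is all the advice of $\mathcal A$.

Let $q=tM$ and let $\alpha$ be the largest power of $1/2$ with $\alpha\le\min\{\tau^2,\Delta/(12q)\}$. Every $\ell$-input function has a circuit of size $O(N)$ and $R$ accepts some string, so $u=O(N)$. Hence $s,m,t,k,q$ and $1/\alpha$ are bounded by a fixed polynomial in $N/\delta$.
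\medskip

\noindent {\bf Detecting entropy.} For $a\in[tm]$ let $b=tm+1-a\in[tm]$. Define a randomized map from $\zo^{tm}$ to $\zo^{k+1}$ by
$$\Phi_a(y)=(A,A',A_ay,U_b),$$
where $A,A'$ are random $tm\times tm$ matrices over $\mathbb F_2$ and $A_a$ consists of the first $a$ rows of $A$. The test $D_a$ takes $q$ strings of length $m$, splits them into $M$ groups of $t$ strings, applies $\Phi_a$ to each group with fresh randomness, and runs $T$ on the results.

\begin{claim}\label{c:entropy}
Let $Y$ and $Z$ be distributions on $\zo^m$ such that $Y$ is $m$-samplable and $H(Z)\ge H(Y)+4\eta$. Then for some $a\in[tm]$,
$$\Pr[D_a(Z^q)=1]-\Pr[D_a(Y^q)=1]\ge\Delta/2.$$
\end{claim}

Write $Y=S(r)$, where $S$ has $m$ gates and $r$ is uniform on $\zo^m$. Take $a=\lceil t(H(Y)+2\eta)\rceil$. Since $t\eta\ge1$ and $H(r|Y)=m-H(Y)$, we have
$$1\le a\le t(H(Z)-\eta)\le tm\qquad\text{and}\qquad b\le t(H(r|Y)-\eta).$$
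Consider the map
$$G(r_1,\dots,r_t,A,A')=\big(A,\ A',\ A_a(S(r_1),\dots,S(r_t)),\ A'_b(r_1,\dots,r_t)\big).$$
It stretches $k$ bits to $k+1$ bits and is computable with $tm+5tm(tm+1)\le5k$ gates. By Lemma \ref{l:hash} with $V=Z$ and constant $W$, the distribution $\Phi_a(Z^t)$ is $\nu$-close to $U_{k+1}$. By Lemma \ref{l:hash} with $V=r$ and $W=Y$, the distribution $\Phi_a(Y^t)$ is $\nu$-close to $G(U_k)$. So the advantage of $D_a$ is at least $\Delta-2M\nu\ge\Delta/2$, which proves the claim. Note that $G$ depends on the unknown sampler, but it appears only in the analysis.
\medskip

\noindent {\bf Finding a correlated feature.} Let $P$ be the target distribution on $\zo^n$, $n\le s$, and fix $i\in[n]$. Let $X$ be the first $i-1$ bits of a sample, and let $p_0(x)$ be the probability that the $i$-th bit is 1 given $X=x$. The learner flips the $i$-th bit independently with probability $\tau$. Call the result $B$. Then
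$$p(x):=\Pr[B=1\mid X=x]=p_0(x)+\tau(1-2p_0(x))\in[\tau,1-\tau].$$
By the choice of $m$, the pair $Y=(X,B)$, padded with zeros to length $m$, is $m$-samplable.

A hypothesis is a function $h$ whose values are multiples of $\alpha$ in $[\tau,1-\tau]$. Let $Z_h=(X,C)$, padded in the same way, where $C=1$ with probability $h(X)$. The learner can sample $Z_h$ by relabelling a sample of $Y$. For a real-valued function $\varphi$ put
$$\cor(\varphi)=\E[(p(X)-h(X))\varphi(X)]=\E[(B-h(X))\varphi(X)].$$

A {\em random feature} is generated as follows. Choose $a\in[tm]$ and $j\in[q]$ uniformly. Draw $z_1,\dots,z_{j-1}$ from $Z_h$ and $y_{j+1},\dots,y_q$ from $Y$, and fix the random bits of $D_a$ at random. Define $\varphi$, with values in $\{-1,0,1\}$, by
$$\varphi(x)=D_a(z_1,\dots,z_{j-1},(x,0),y_{j+1},\dots,y_q)-D_a(z_1,\dots,z_{j-1},(x,1),y_{j+1},\dots,y_q).$$

\begin{claim}\label{c:feature}
If $H(Z_h)\ge H(Y)+4\eta$, then a random feature satisfies $\cor(\varphi)\ge3\alpha$ with probability at least $3\alpha/(tm)$.
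\end{claim}

With probability $1/(tm)$ we choose the value $a$ from Claim \ref{c:entropy}. For this $a$ and a fixed $j$, the expectation of $\cor(\varphi)$ equals
$$\Pr[D_a(Z_h^j,Y^{q-j})=1]-\Pr[D_a(Z_h^{j-1},Y^{q-j+1})=1].$$
Averaging over $j$ gives $\E\,\cor(\varphi)\ge\Delta/(2q)\ge6\alpha$. As $\cor(\varphi)\le1$, the claim follows.
\medskip

\noindent {\bf The learner for one bit.} Start with $h=1/2$ and repeat the following round, for at most $1/\alpha^2$ rounds.
\begin{itemize}
\item[1.] Form a list of $J$ independent random features and of all functions $\pm\mathbf 1[h(x)\le\theta]$, where $\theta\in[0,1]$ is a multiple of $\alpha$.
\item[2.] Estimate $\cor(\varphi)$ for each $\varphi$ in the list from $J$ fresh samples of $Y$.
\item[3.] If some estimate is at least $2\alpha$, take the corresponding $\varphi$ and replace $h$ by $h+\alpha\varphi$, clipped to $[\tau,1-\tau]$. Otherwise output $h$.
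\end{itemize}
By Hoeffding's inequality and Claim \ref{c:feature}, we can choose $J=poly(N/\delta)$ so that, with probability at least $1-2^{-N}/s$, the following holds in every round. All estimates have error at most $\alpha$, and if $H(Z_h)\ge H(Y)+4\eta$ then the list contains a function with $\cor(\varphi)\ge3\alpha$. Assume from now on that this is the case.

Each update uses a function with $\cor(\varphi)\ge\alpha$ and $|\varphi|\le1$, so
$$\E(p-h-\alpha\varphi)^2\le\E(p-h)^2-\alpha^2.$$
Clipping can only bring the hypothesis closer to $p$. Initially $\E(p-h)^2\le1/4$, so the learner outputs some $h$ within the allowed number of rounds. The samples inside a random feature are constants, and a threshold function reuses the computed value of $h$. Thus each round adds only $poly(N/\delta)$ gates to the circuit for $h$, and the total time is $poly(N/\delta)$.
\medskip

\noindent {\bf Accuracy.} In the last round every function in the list has $\cor(\varphi)<3\alpha$. This has two consequences. First,
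\begin{equation}\label{e:ent}
\E\,H(h(X))-\E\,H(p(X))=H(Z_h)-H(Y)<4\eta.
\end{equation}
Second, $|\cor(\mathbf 1[h\le\theta])|<3\alpha$ for all real $\theta\in[0,1]$, including the constant function given by $\theta=1$. Let $\psi(v)=\log((1-v)/v)$. For $v\in[\tau,1-\tau]$,
$$\psi(v)=\psi(1-\tau)+\int_\tau^{1-\tau}\mathbf 1[v\le\theta]\,|\psi'(\theta)|\,d\theta.$$
The coefficients in this representation have total absolute value $3\psi(\tau)\le3\log(1/\tau)$. Therefore
\begin{equation}\label{e:cal}
|\cor(\psi\circ h)|\le9\alpha\log(1/\tau)\le9\tau\le\eta.
\end{equation}
For numbers $w\in[0,1]$ and $v\in(0,1)$ we have the identity
\begin{equation}\label{e:breg}
\KL(w\|v)=H(v)-H(w)+(w-v)\psi(v).
\end{equation}
Together, (\ref{e:ent})--(\ref{e:breg}) give $\E\,\KL(p(X)\|h(X))\le5\eta$.

It remains to undo the noise. Adding an independent bit of entropy $H(\tau)$ raises the entropy by at most $H(\tau)$. So by (\ref{e:breg}), at every point $x$,
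$$\KL(p_0\|h)-\KL(p\|h)=H(p)-H(p_0)+(p_0-p)\psi(h)\le H(\tau)+\tau\log(1/\tau)\le4\sqrt\tau=\eta,$$
where we used $\tau\log(1/\tau)\le H(\tau)\le2\sqrt\tau$. Hence $\E\,\KL(p_0(X)\|h(X))\le6\eta\le\epsilon/s$.

The algorithm $\mathcal A$ runs this learner for each $i\in[n]$ and outputs the resulting model. By (\ref{e:chain}) and the union bound, it has error at most $\epsilon$ with probability at least $1-2^{-N}$. \qed
\bigskip

If $R$ has density $1/N^{O(1)}$ and circuits of size $N^{O(1)}$, we can substitute these circuits for the oracle and hardwire the advice. The learner and its model then become ordinary circuits of size $N^{O(1)}$.

\section{Equivalences and learning speedup}

Consider the following tasks with a size parameter $s$. In each of them the learner must succeed on every target.
\begin{itemize}
\item[(a)] Learn $\Circuit[s]$, on $n\le s$ inputs, over the uniform distribution with membership queries, up to error $1/3$ with confidence $1/2$.
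\item[(b)] Learn the same class over the uniform distribution with random examples, up to error $1/s$ with confidence $1-2^{-s}$.
\item[(c)] Given samples of an unknown $s$-samplable pair $(X,B)$, where $B$ is a bit, output with probability $1-2^{-s}$ a circuit $g$ with $\Pr[g(X)\ne B]\le\min_f\Pr[f(X)\ne B]+1/s$. The minimum is over all Boolean functions.
\item[(d)] Learn $s$-samplable distributions up to error $1/s$ with confidence $1-2^{-s}$.
\end{itemize}

\begin{theorem}[Equivalence of learning tasks]\label{t:equiv}
Fix any one of the tasks (a)--(d).
\begin{itemize}
\item[1.] The task is solvable by circuits of size $s^{O(1)}$ if and only if for some $\gamma>0$ there is a \Ppoly-natural property useful against $\Circuit[2^{\gamma\ell}]$.
\item[2.] The task is solvable by circuits of size $2^{s^{o(1)}}$ if and only if for every $d$ there is a \Ppoly-natural property useful against $\Circuit[\ell^d]$.
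\end{itemize}
\end{theorem}

The passage from learning to natural properties is known, cf. \cite{OS}. We include it in the form we need.

\begin{lemma}[Natural properties from learning]\label{l:conv}
Let $N=2^\ell$ and $2\le w\le N$. Assume that $\ell$-input functions in $\Circuit[u]$ are learnable with membership queries by a circuit of size $w$, with confidence $1/N$, up to error $1/2-\sqrt{w/N}$. Then there is a property of density $1/2$ useful against $\Circuit[u]$ and computable by a circuit of size $N^{O(1)}$.
\end{lemma}

\proof There are at most $2^N$ targets. By the union bound, there is a list of $N^2$ settings of the learner's random bits such that every target is learned with at least one of them. Given a truth-table $y$, run the learner with each setting, answering its queries according to $y$. Reject if some output agrees with $y$ on at least a $(1/2+\sqrt{w/N})$-fraction of inputs. All functions in $\Circuit[u]$ are rejected. There are fewer than $2^{w+1}$ possible outputs, and each has the required agreement with a random $y$ with probability at most $e^{-2w}$. So a random $y$ is rejected with probability at most $1/2$. \qed

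\proof[Proof of Theorem \ref{t:equiv}] To solve (d) from a natural property, apply Theorem \ref{t:main} with $\epsilon=1/s$. In part 1 take $\ell=\lceil C\log s\rceil$ for a large constant $C$. Then $u\le2^{\gamma\ell}$ and the learner has size $s^{O(1)}$. In part 2 take $\ell=\lceil s^\gamma\rceil$ for an arbitrary $\gamma\in(0,1)$. Then $u\le\ell^d$ for some $d$ and the learner has size $2^{O(s^\gamma)}$.

To solve (c), use (d) with parameter $4s^2$. Let $h$ be the last circuit of the model, let $p(x)=\Pr[B=1\mid X=x]$, and let $g(x)=1$ iff $h(x)\ge1/2$. The error of $g$ exceeds the optimum by at most $2\E|p(X)-h(X)|$. By Pinsker's and Jensen's inequalities and (\ref{e:chain}), this is at most $2\sqrt{1/(4s^2)}=1/s$.

Task (b) is a special case of (c) with parameter $s+1$, and a solution of (b) solves (a). Finally, suppose (a) is solvable. In part 1 use it with $s=2^{\gamma\ell}$ for a small $\gamma>0$, and in part 2 with $s=\ell^d$. In both cases the learner for $\ell$-input functions has size at most $2^{\ell/2}$ for large $\ell$, and Lemma \ref{l:conv} applies. \qed
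\bigskip

In particular, $\MCSP\in\Ppoly$ implies that all four tasks have polynomial-size solutions. Equivalently, worst-case hardness of learning any one family of efficiently samplable distributions, against polynomial-size circuits, rules out \Ppoly-natural proofs of exponential lower bounds.

\begin{corollary}[Speedup without queries]\label{c:speed}
Assume that for every $d$ and all large $n$, circuits of size $n^d$ with $n$ inputs are learnable over the uniform distribution with membership queries by circuits of size $2^n/n$, with confidence $1/2$, up to error $1/3$. Then the tasks (a)--(d) are solvable by circuits of size $2^{s^{o(1)}}$. The same holds if the assumed learners have size $2^{O(n^\beta)}$, confidence $1/n$ and error $1/2-2^{-O(n^\beta)}$, for some $\beta<1$.
\end{corollary}

\proof In both cases Lemma \ref{l:conv} gives the natural properties required in part 2 of Theorem~\ref{t:equiv}. \qed

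\section{Limits of relativizing constructions}

The proof of Theorem \ref{t:main} treats samplers as black boxes, so it holds relative to every oracle. We now show that such a proof cannot avoid advice and cannot reach arbitrary distributions of examples.

The size of an oracle circuit is its number of wires. A {\em predictor} receives labelled examples and one more point from the same distribution, and guesses the label of that point. A learner with error $1/10$ and confidence $9/10$, followed by an evaluation of its hypothesis, is a predictor with success probability at least $4/5$.

\begin{theorem}[Advice and samplability are needed]\label{t:oracle}
There is an oracle $O$ relative to which there is a property of density $1/2$, decidable in polynomial time and useful against $\Circuit^O[2^{\ell/2}]$, and the following hold.
\begin{itemize}
\item[1.] For every $d\ge1$ and every randomized oracle machine running in time $2^{n/10}$, for infinitely many $n$ there is an $n$-input $f\in\Circuit^O[O(n^d)]$ such that, with any advice of length $n^d$, the machine predicts $f$ from uniformly random examples with probability less than $1/2+2^{-n/10}$.
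\item[2.] For infinitely many $n$, for every randomized oracle circuit of size $2^{n/10}$ there are an $n$-input $f\in\Circuit^O[O(n)]$ and a distribution of examples over which the circuit predicts $f$ with probability less than $1/2+2^{-n/10}$.
\end{itemize}
\end{theorem}

Part 1 shows that the advice must be at least linear in the size of the target, while Theorem \ref{t:main} uses a polynomial amount. Part 2 is a variant, for non-uniform learners, of a barrier of Hirahara and Nanashima \cite{HN21}; see also \cite{BKLST}. Its proof uses a moment argument in the style of Impagliazzo \cite{Imp}.

\proof The oracle has two parts, $F$ and $R$. For $N=2^\ell$, let $E_N$ be the set of truth-tables of $\ell$-input oracle circuits of size at most $\sqrt N$. It depends only on the oracle at lengths up to $\sqrt N$. For large $N$ there are at most $2^v$ such circuits, where $v=\lceil N^{0.6}\rceil$. We will choose sets $B_N\subseteq\zo^N$ with $|B_N|\le2^{2N/3}$ and let $R$ reject exactly $E_N\cup B_N$, by induction on $N$. Then $R$ is the required natural property.

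The construction proceeds in stages. Each pair consisting of a machine and a number $d$, and also the requirement of part 2, is assigned infinitely many stages. Stage $i$ has a sufficiently large input length $n=n_i>2^{n_{i-1}}$ divisible by 10, a time bound $t=2^{n/10}$ and a key length $\kappa=\kappa_i$. It defines $F$ on strings of length $\kappa+n$ and the sets $B_N$ for $\kappa_i^2\le N<\kappa_{i+1}^2$. On all remaining lengths both parts of the oracle are 0. The values of $R$ at lengths below $\kappa^2$ are fixed before the stage, and later stages do not affect lengths up to $t$. Within a stage, $R^*$ denotes the version of $R$ which at lengths $N\ge\kappa^2$ rejects only $B_N$.
\medskip

\noindent {\bf A stage for part 1.} Let $\kappa=n^d+2n$. Choose $\omega=(w,f)$ uniformly, with $w\in\zo^\kappa$ and $f:\zo^n\to\zo$. Set $F(wx)=f(x)$, and $F(w'x)=0$ for $w'\ne w$. Then $f$ has an oracle circuit of size $O(n^d)$. Inductively define
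$$B_N=\{y:\ \Pr_\omega[y\in E_N(\omega)]\ge2^{-N/2}\}.$$
This set does not depend on the choice of $\omega$, and $|B_N|\le2^{v+N/2}$.

Fix an advice string. In the {\em ideal run} the machine receives genuine examples of $f$, on at most $t$ points including the point to be predicted. However, its queries to $F$ of length $\kappa+n$ are answered by 0, and its queries to $R$ are answered by $R^*$. The real run is the same unless the ideal run queries some $wx$, or some $y\in E_N(\omega)\setminus B_N$ with $\kappa^2\le N\le t$. The ideal run is independent of $w$, so the first event has probability at most $t2^{-\kappa}$.

\begin{claim}
Fix $j\le t$ and $N\ge\kappa^2$. The $j$-th query of the ideal run is a query to $R$ from $E_N(\omega)\setminus B_N$ with probability at most $3\cdot2^{-v}$.
\end{claim}

Let $Y$ be this query if it is a query to $R$ from $\zo^N\setminus B_N$, and let $Y$ be undefined otherwise. Call $y$ heavy if $\Pr[Y=y]\ge2^{-6v}$, and light otherwise. There are at most $2^{6v}$ heavy strings, and none of them is in $B_N$. So $E_N(\omega)$ contains a heavy string with probability at most $2^{6v-N/2}\le2^{-v}$.

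For light strings, let $Y'$ come from a second ideal run with the same $f$ and independent points and random bits. By the Cauchy-Schwarz inequality,
$$\Pr[Y\in E_N(\omega),\ Y\text{ light}]^2\le2^v\,\E_f\sum_{y\text{ light}}\Pr[Y=y\mid f]^2=2^v\Pr[Y=Y',\ Y\text{ light}].$$
The two runs share at least $3v$ points with probability at most $(t^2/2^n)^{3v}\le2^{-3v}$. If they share fewer, every outcome of their labels is at most $2^{3v}$ times as likely as it would be if the runs used independent functions. Hence
$$\Pr[Y=Y',\ Y\text{ light}]\le2^{-3v}+2^{3v}\sum_{y\text{ light}}\Pr[Y=y]^2\le2\cdot2^{-3v}.$$
Light strings thus contribute at most $\sqrt2\cdot2^{-v}$, which proves the claim.
\medskip

Since $v\ge\kappa^{1.2}$, the real and ideal runs differ with probability at most $t2^{-\kappa}+3t^22^{-\kappa^{1.2}}\le2^{-n^d-n}$. By Markov's inequality and the union bound, for all but a $2^{-n/2}$-fraction of $\omega$ they differ with probability at most $2^{-n/2}$, for every advice string.

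For fixed advice, the success probability of the ideal run is a function of $f$ with expectation at most $1/2+t/2^n$. Changing one value of $f$ changes it by at most $t/2^n$. By McDiarmid's inequality, it exceeds its expectation by $2^{-n/4}$ with probability at most $\exp(-2^{0.3n})$. A union bound over the advice strings now gives $\omega$ for which the real run always succeeds with probability at most $1/2+t/2^n+2^{-n/4}+2^{-n/2}<1/2+1/t$. We fix this $\omega$.
\medskip

\noindent {\bf A stage for part 2.} Let $\kappa=n$. For each $w\in\zo^n$ choose independently a random function $\pi_w:\zo^{n/2}\to\zo^{n/2}$. For $x=x'x''$ with $|x'|=|x''|=n/2$, set $f_w(x)=F(wx)=1$ iff $\pi_w(x')=x''$. To draw an example for $f_w$, choose $x'$ and the label uniformly, and then choose $x''$ uniformly among the strings giving that label.

For $N>t$ let $B_N$ be empty. For $\kappa^2\le N\le t$, define $B_N$ inductively as the set of tables obtainable in the following way. Evaluate a circuit of size at most $\sqrt N$ on all $N$ inputs, using $R^*$, the earlier parts of $F$, and arbitrary consistent answers to queries of length $2n$ to $F$, of which at most $2v$ distinct ones are answered by 1. The table is determined by the circuit and the positions of the first occurrences of these queries among at most $N^{3/2}$ queries. So $|B_N|\le2^vN^{4v}\le2^{2N/3}$, and $R^*$ does not depend on $\pi$.

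If we use the true $F$ in such an evaluation, each new query of length $2n$ is answered by 1 with conditional probability at most $2\cdot2^{-n/2}$. A fixed circuit therefore finds $2v$ distinct ones with probability at most $(2N^{3/2}2^{-n/2})^{2v}\le2^{-nv/2}$. With probability at least $1/2$ this happens for no circuit and no $N\le t$. In that case, by induction on $N$, we have $E_N\subseteq B_N$, and so $R=R^*$ at all lengths up to $t$.

Fix a deterministic predictor of size $t$ with oracles $F$ and $R^*$. Let $\xi(\pi)$ be its success probability on $f_w$ for a random $w$. Run $r=t^5$ independent experiments with the same $\pi$. Before each experiment, condition on the previous ones and on all functions $\pi_{w'}$ which they queried or used as targets. This reveals at most $r(t+1)$ keys, and the other functions remain independent and uniform.

The new key $w$ is among the revealed ones with probability at most $r(t+1)/2^n$. If it is not, replace $\pi_w$ in the oracle, but not in the examples, by a fresh random function. The view of the predictor is now independent of which unrevealed key was chosen. So it makes a query with key $w$ with probability at most $2t/2^n$, and without such a query the replacement has no effect. In the modified experiment, the first half of the point to be predicted is new except with probability $t/2^{n/2}$, and then its label is independent of the view. Altogether, the conditional success probability is at most $1/2+2^{-n/4}$.

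It follows that $\E_\pi[\xi(\pi)^r]\le(1/2+2^{-n/4})^r$, and by Markov's inequality
$$\Pr_\pi[\xi(\pi)\ge1/2+1/t]\le(1-1/t)^r\le e^{-t^4}.$$
There are only $2^{O(t\log t)}$ predictors of size $t$. Hence we can fix $\pi$ such that $R=R^*$ up to length $t$ and every deterministic predictor has $\xi(\pi)<1/2+1/t$. By averaging, the same holds for randomized predictors, and each of them fails on some $f_w$. \qed

\section{Concluding remarks and open problems}

\noindent {\bf Cryptography versus learning.} Pich \cite[Question 2]{P} asks whether the absence of strong pseudorandom generators implies that p-size circuits are learnable. We do not settle this. By Corollary \ref{c:speed}, the weak learner asked for there would already learn all samplable distributions from independent samples in size $2^{s^{o(1)}}$. The remaining difficulty is that the generators which fool the tests in Theorem \ref{t:break} need not be easy to find. An oracle of Ren and Santhanam \cite{RS}, relative to which neither natural proofs nor auxiliary-input one-way functions exist, suggests that this difficulty is real.
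\medskip

\noindent {\bf Uniform learning from exact circuit minimization.} The property in Theorem \ref{t:oracle} is free to reject some hard functions, and the proof uses this freedom. Does $\MCSP\in{\sf BPP}$ give a uniform learner from random examples?
\medskip

\noindent {\bf Adversarial labels.} In task (c) the joint distribution of points and labels is samplable. Do natural properties suffice to compete with the best small circuit when the points are uniform and the labels are arbitrary?
\medskip

\noindent {\bf Restricted circuit classes.} Our tree composes many circuits, so the argument does not apply to classes of bounded depth. Under lattice assumptions, natural proofs do not imply distribution-free learning for every class \cite{Kar}. For which classes, such as ${\sf NC}^1$ or ${\sf TC}^0$, do natural proofs of superpolynomial lower bounds give learning from uniformly random examples?

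\begin{thebibliography}{00}

\bibitem{BCKRS} Binnendyk E., Carmosino M., Kolokolova A., Ramyaa R., Sabin M.; {\it Learning with distributional inverters}; ALT, 2022.

\bibitem{BKLST} Blanc G., Koch C., Lange J., Strassle C., Tan L.-Y.; {\it Samplability makes learning easier}; ITCS, 2026.

\bibitem{BFKL} Blum A., Furst M., Kearns M., Lipton R.; {\it Cryptographic primitives based on hard learning problems}; CRYPTO, 1993.

\bibitem{CIKK} Carmosino M., Impagliazzo R., Kabanets V., Kolokolova A.; {\it Learning algorithms from natural proofs}; CCC, 2016.

\bibitem{GK} Goldberg H., Kabanets V.; {\it Improved learning from Kolmogorov complexity}; CCC, 2023.

\bibitem{GNO} Goldberg H., Nanashima M., Oliveira I.C.; {\it Learning, compression, and meta-complexity}; arXiv:2610.16535, 2026.

\bibitem{GGM} Goldreich O., Goldwasser S., Micali S.; {\it How to construct random functions}; Journal of the ACM, 33(4):792-807, 1986.

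\bibitem{GHKRW} Gopalan P., Hu L., Kim M.P., Reingold O., Wieder U.; {\it Loss minimization through the lens of outcome indistinguishability}; ITCS, 2023.

\bibitem{HILL} H{\aa}stad J., Impagliazzo R., Levin L., Luby M.; {\it A pseudorandom generator from any one-way function}; SIAM Journal on Computing, 28(4):1364-1396, 1999.

\bibitem{HN21} Hirahara S., Nanashima M.; {\it On worst-case learning in relativized Heuristica}; FOCS, 2021.

\bibitem{HN23} Hirahara S., Nanashima M.; {\it Learning in Pessiland via inductive inference}; FOCS, 2023.

\bibitem{HN25} Hirahara S., Nanashima M.; {\it Complexity-theoretic universal inductive inference}; ECCC TR25-092, 2025.

\bibitem{ILO} Ilango R., Loff B., Oliveira I.C.; {\it NP-hardness of circuit minimization for multi-output functions}; CCC, 2020.

\bibitem{Imp} Impagliazzo R.; {\it Relativized separations of worst-case and average-case complexities for NP}; CCC, 2011.

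\bibitem{Kar} Karchmer A.; {\it Distributional PAC-learning from Nisan's natural proofs}; ITCS, 2024.

\bibitem{KMRRSS} Kearns M., Mansour Y., Ron D., Rubinfeld R., Schapire R., Sellie L.; {\it On the learnability of discrete distributions}; STOC, 1994.

\bibitem{MS} Maurer U., Sj\"odin J.; {\it A fast and key-efficient reduction of chosen-ciphertext to known-plaintext security}; EUROCRYPT, 2007.

\bibitem{NR} Naor M., Reingold O.; {\it Synthesizers and their application to the parallel construction of pseudo-random functions}; Journal of Computer and System Sciences, 58(2):336-375, 1999.

\bibitem{OS} Oliveira I.C., Santhanam R.; {\it Conspiracies between learning algorithms, circuit lower bounds, and pseudorandomness}; CCC, 2017.

\bibitem{P} Pich J.; {\it Learning algorithms from circuit lower bounds}; arXiv:2012.14095, 2020.

\bibitem{RR} Razborov A.A., Rudich S.; {\it Natural proofs}; Journal of Computer and System Sciences, 55(1):24-35, 1997.

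\bibitem{RS} Ren H., Santhanam R.; {\it A relativization perspective on meta-complexity}; STACS, 2022.

\bibitem{TTV} Trevisan L., Tulsiani M., Vadhan S.; {\it Regularity, boosting, and efficiently simulating every high-entropy distribution}; CCC, 2009.

\bibitem{Vad} Vadhan S.; {\it On learning vs. refutation}; COLT, 2017.

\bibitem{VZ} Vadhan S., Zheng C.J.; {\it Characterizing pseudoentropy and simplifying pseudorandom generator constructions}; STOC, 2012.

\bibitem{Val} Valiant L.; {\it A theory of the learnable}; Communications of the ACM, 27(11):1134-1142, 1984.

\end{thebibliography}
\end{document}
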